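\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\para}[1]{\vspace{3mm}\noindent\textbf{#1.}}

\title[Global Euclidean rigidity for H\"older metrics]{The anisotropic Calder\'on problem: global rigidity of the Euclidean metric among H\"older metrics}
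\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact Riemannian manifold of dimension at least three which has the Dirichlet-to-Neumann map of a Euclidean domain is isometric to that domain, provided its metric is H\"older continuous with exponent greater than $1/2$. No smallness or topological assumption is made. The metric may also jump across interfaces, and may be merely bounded and measurable on a closed nowhere dense set which does not disconnect the manifold. Unique continuation fails in these classes. It is replaced by an iteration in the frequency, based on a Carleman estimate for families of solutions that are holomorphic in a complex frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calder\'on's problem \cite{Cal80} is to recover the conductivity $A$ in the equation $\diver(A\nabla u)=0$ from the Cauchy data of its solutions, that is, from the Dirichlet-to-Neumann (DN) map. In dimensions $n\ge3$, smooth scalar conductivities are determined by these data \cite{SU87}. A matrix conductivity corresponds to a Riemannian metric through $A=(\det g)^{1/2}g^{-1}$, and can be determined only up to a change of variables that fixes the boundary. In the plane, this is the only ambiguity even for bounded measurable conductivities \cite{ALP05}.

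For $n\ge3$, uniqueness was long known only in special classes, such as real analytic metrics \cite{LeeU89,LU01,LLS20}. Lin \cite{Lin26} proved that a smooth metric with the DN map of the Euclidean metric $e$ is isometric to $e$ if it is close to $e$ in $C^{k,\alpha}$, where $k+\alpha>n/2+1$. Mu\~noz-Thon and Stefanov \cite{MS26} independently obtained such a result in $H^s$, $s>n/2+1$, and extended it to conformally Euclidean backgrounds. A manuscript of OpenAI \cite{OAI26a} then established uniqueness for arbitrary smooth metrics, with data on any boundary patch; see also \cite{CO26,Loc26}. This removes the smallness assumption for smooth metrics. That proof uses the smoothness of both metrics, and it relies on unique continuation.

Below Lipschitz regularity the situation is different. Unique continuation fails for coefficients of every H\"older exponent less than one \cite{Pli63,Mil74,Man98}, and this failure produces H\"older counterexamples to uniqueness with partial data \cite{DKN19}. With full data, uniqueness fails for bounded measurable scalar conductivities \cite{OAI26b,CJLT26}, and degenerate anisotropic conductivities can have exactly the Euclidean DN map \cite{GLU03}. The positive results for H\"older coefficients that we are aware of concern scalar conductivities; for example, \cite{CJLT26} treats the exponents $\alpha>\sqrt3-1$.

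This paper proves that the Euclidean metric is globally rigid among all anisotropic metrics of class $C^{0,\alpha}$ with $\alpha>1/2$.

\para{Main results}
Let $\Omega\subset\R^n$ be a smooth bounded connected domain. Let $M$ be a compact connected smooth $n$-manifold whose boundary is identified with $\p\Omega$ by a diffeomorphism. One may take $M=\ol\Omega$. For a bounded measurable uniformly positive metric $g$ on $M$, the DN map is given by
\[
\langle\Lambda_gf,f'\rangle=\int_M\langle du_f,du_{f'}\rangle_g\,dV_g,\qquad f,f'\in H^{1/2}(\p\Omega),
\]
where $u_f$ is the $g$-harmonic function with trace $f$. We write $\Lambda_e$ for the DN map of $(\ol\Omega,e)$. Let $Y:M\to\R^n$ be the $g$-harmonic extension of the Cartesian coordinates of $\p\Omega$.

\begin{theorem}[Global rigidity among H\"older metrics]\label{thm:main}
Let $n\ge3$ and $1/2<\alpha<1$. If $g$ is a Riemannian metric of class $C^{0,\alpha}$ on $M$ and $\Lambda_g=\Lambda_e$, then $Y$ is a $C^{1,\alpha}$ diffeomorphism of $M$ onto $\ol\Omega$ and $g=Y^*e$. It is the only boundary fixing diffeomorphism with this property.
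\end{theorem}

This contains \cite[Theorem~1.1]{Lin26}; see Remark~\ref{rem:normal} for the normalization of the DN map used there. The proof also allows discontinuous metrics. Call $p\in M$ \emph{regular} if $g$ is $C^{0,\alpha}$ near $p$, or if $p$ is an interior point lying on a smooth hypersurface such that, near $p$, the metric is $C^{0,\alpha}$ up to the hypersurface from each side.

\begin{theorem}[Interfaces and singular sets]\label{thm:rough}
Let $n\ge3$ and $1/2<\alpha<1$. Let $g$ be a bounded measurable uniformly positive metric on $M$. Suppose that the set of regular points is dense, is connected, and meets every component of $\p M$. If $\Lambda_g=\Lambda_e$, then $Y$ is a bi-Lipschitz homeomorphism of $M$ onto $\ol\Omega$ and $g=Y^*e$ almost everywhere.
\end{theorem}

The natural final statement would be Theorem~\ref{thm:rough} with no assumption on the regular points. We neither prove nor disprove it, and we do not claim that the exponent $1/2$ is sharp for the inverse problem. Our theorems use full data and a Euclidean reference metric, so they do not contain the result of \cite{OAI26a} for two smooth metrics.

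\para{Harmonic coordinate reduction and the local theorem}
In harmonic coordinates, the Laplace--Beltrami equation takes the form $\Delta u+H:\nabla^2u=0$ with $H$ trace free. Let $B$ be the open unit ball and $\R^n_+=\{x_n>0\}$. After a M\"obius transformation, Theorem~\ref{thm:rough} reduces to the following statement. The rest of the manifold enters it only through a maximum principle.

\begin{theorem}[Local rigidity in harmonic gauge]\label{thm:local}
Let $n\ge3$ and $1/2<\alpha<1$. There is $\eps_0=\eps_0(n,\alpha)\in(0,1)$ with the following property. Let $H$ be a real symmetric trace free matrix field on $\R^n_+$ such that $H=0$ outside $B$ and $\|H\|_{C^{0,\alpha}}\le\eps_0$. Suppose that a linear map $h\mapsto u_h$ assigns to each complex-valued harmonic function $h$ on $\R^n$ a $C^2$ solution of
\[
\Delta u_h+H:\nabla^2u_h=0\quad\text{in }\R^n_+,
\]
and that the following conditions hold.
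\begin{itemize}
\item[(U1)] $u_h=h$ outside $B$. If $h$ is affine, then $u_h=h$ everywhere.
\item[(U2)] If $0<s\le1$, then on $\ol B\cap\{0<x_n\le s\}$,
\[
|u_h|\le\max\Big\{\sup_{\ol B\cap\{x_n=s\}}|u_h|,\ \sup_{\ol B\cap\{x_n\le s\}}|h|\Big\}.
\]
\end{itemize}
Then $H=0$ in $\{x_n\ge1/2\}$.
\end{theorem}

\para{Complex null vectors}
The dot product is extended bilinearly to $\C^n$. We set
\[
\cZ=\{a+ib:\ a,b\in\R^n,\ |a|=|b|=1,\ a\cdot b=0\},\qquad \zeta_0=e_1+ie_2,
\]
and $\cZ_\delta=\{\zeta\in\cZ:|\zeta-\zeta_0|<\delta\}$. For $k\in\C$ and $\zeta\in\cZ$, the function $e^{k\zeta\cdot x}$ is harmonic. We write the associated solution as $e^{k\zeta\cdot x}m(x,k,\zeta)$.

\para{Outline of the proof}
Theorem~\ref{thm:local} follows by alternating two implications. The first says that if $m$ is close to $1$ for $|k|\le\tau$, then $H$ has size about $\tau^{-\alpha}$, and its averages at a scale slightly above $1/\tau$ have size about $\tau^{-2\alpha}$. The second says that these bounds give polynomial control of $m$ for $|k|$ up to a larger power of $\tau$. Hadamard's three circles theorem then restores the first hypothesis at frequency $\tau^{1+\kappa}$ for a fixed $\kappa>0$. Each round is valid on a slightly smaller region, and the losses are summable.

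The second implication is the main step. The Carleman estimate in \cite{Lin26} absorbs a perturbation of the principal part of size $\tau^{-1}$. By using that $m$ is holomorphic in $k$, we absorb perturbations of size almost $\tau^{-1/2}$. This is the source of the condition $\alpha>1/2$. The estimate needs an initial bound $|m|\le e^{\eta\tau}$ with $\eta$ small. We carry such a bound inward from the exterior of $B$ by a chain of Kelvin transforms.

The exterior-normalized exponentials, the harmonic gauge, and the splitting of $H$ into low and high frequencies come from \cite{Lin26,MS26}. The plan of crossing the frontier of the known region at a touching ball, by showing that the functionals $h\mapsto u_h(x)$ are increasingly local, follows \cite{OAI26a}. The use of Green functions and evaluation functionals goes back to \cite{LU01,LLS20}. A Kelvin transform was used for the linearized local problem in \cite{DKSU09}.

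\para{Organization of the paper}
Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:carleman} proves the Carleman estimate and its consequence in thin tubes. The two implications above are proved in Sections~\ref{sec:prop} and \ref{sec:freq}, and the latter ends with the proof of Theorem~\ref{thm:local}. Section~\ref{sec:metric} proves Theorems~\ref{thm:main} and \ref{thm:rough}.

\section{Harmonic polynomials and exterior-normalized solutions}\label{sec:prelim}

We fix $\sigma=(2\alpha-1)/8$, so that $\alpha=\frac12+4\sigma$ and $0<\sigma<1/8$. Unless stated otherwise, the constants $C$ and $c$, and the thresholds meant by ``large'' and ``small'', depend only on $n$ and $\alpha$.

Fix a radial $\varrho\in C_c^\infty(B)$ with integral one. Put $\varrho^0=\varrho$, $\varrho^j=x_j\varrho$ for $1\le j\le n$, and $\varrho^j_\lambda=\lambda^n\varrho^j(\lambda\,\cdot)$. We measure the averages of $H$ at scale $1/\lambda$ by
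\[
\langle H\rangle_\lambda(x)=\max_{0\le j\le n}|\varrho^j_\lambda*H(x)|.
\]

\para{Interior estimates}
We say that $U\in C^2$ solves an \emph{$\eps$-equation} if
\[
\Delta U+H:\nabla^2U+b_1\cdot\nabla U+b_0U=0
\]
with real continuous coefficients bounded by $\eps$. For small $\eps$ and concentric balls of radii $r/2$ and $r\le1$, the estimates of \cite[Chapter~9]{GT} give
\begin{equation}\label{eq:interior}
r^{n/2}\sup_{B_{r/2}}|U|+\sum_{j\le2}r^j\|\nabla^jU\|_{L^2(B_{r/2})}\le C\|U\|_{L^2(B_r)}.
\end{equation}

\para{Harmonic polynomials}
Let $d_j\le C(1+j)^{n-2}$ be the dimension of the space of spherical harmonics of degree $j$. Let $F$ be harmonic on a ball $\cG$, with $|F|\le1$. Its homogeneous parts at the center satisfy $|F_j|\le d_j$ on $\cG$. Hence its Taylor polynomial $T_DF$ of degree at most $D$ satisfies
\begin{equation}\label{eq:taylor}
\begin{gathered}
|F-T_DF|\le C\gamma^{-n}e^{-\gamma D/2}\quad\text{on }(1-\gamma)\cG,\quad 0<\gamma<1,\\
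|T_DF|\le C(2t)^D\quad\text{on }t\cG,\quad t\ge1,
\end{gathered}
\end{equation}
where $t\cG$ denotes the concentric dilate.

\begin{lemma}[From an open set of directions to all directions]\label{lem:directions}
Let $0<\delta\le1/2$.
\begin{itemize}
\item[(i)] A polynomial $p$ of degree at most $j$ on $\C^n$ satisfies $\sup_{\cZ}|p|\le\delta^{-Cj}\sup_{\cZ_\delta}|p|$.
\item[(ii)] Let $\ell$ be a linear functional on harmonic functions on $\R^n$, continuous for locally uniform convergence. Suppose that $|\ell(e^{k\zeta\cdot y})|\le S$ for $|k|\le\tau$ and $\zeta\in\cZ_\delta$. Then, with $\tau'=\delta^C\tau$, we have $|\ell(e^{k\zeta\cdot y})|\le2S$ for $|k|\le\tau'$ and all $\zeta\in\cZ$. Moreover,
\[
|\ell(F)|\le CS\sup_{|y|\le D/\tau'}|F|
\]
for every harmonic polynomial $F$ of degree at most $D$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $n\ge3$, every point of $\cZ$ is obtained from $\zeta_0$ by a fixed finite sequence of rotations in coordinate planes. The value of $p$ is a trigonometric polynomial of degree at most $j$ in each angle. The supremum of such a trigonometric polynomial is at most $(C/\delta)^{2j}$ times its supremum on $[-c\delta,c\delta]$, by Lagrange interpolation. Applying this to each angle proves (i).

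For (ii), the function $p_j(\zeta)=\ell((\zeta\cdot y)^j)$ is the restriction to $\cZ$ of a homogeneous polynomial of degree $j$. Cauchy's estimate and (i) give $|p_j|\le Sj!(2\tau')^{-j}$ on $\cZ$, which proves the first assertion. Averaging $((a+ib)\cdot y)^j$ over $b$ gives the zonal harmonic with pole $a$. Thus
\[
F_j(y)=d_j\int_{\cZ}F_j(\Real\zeta)(\zeta\cdot y)^j\,d\zeta
\]
for the invariant probability measure on $\cZ$. With $r=D/\tau'$, we obtain
\[
|\ell(F_j)|\le Sd_j^2\,j!\,(2\tau'r)^{-j}\sup_{|y|\le r}|F|\le Sd_j^2\,2^{-j}\sup_{|y|\le r}|F|
\]
for $j\le D$. Summing over $j$ finishes the proof.
\end{proof}

\para{The conjugated equation}
Assume the hypotheses of Theorem~\ref{thm:local}. Taking $s=1$ in (U2) gives $|u_h|\le\sup_B|h|$ on $B\cap\R^n_+$. Hence
\[
m(x,k,\zeta)=e^{-k\zeta\cdot x}u_{\exp(k\zeta\cdot)}(x)=\sum_{j\ge0}k^jm_j(x,\zeta)
\]
is entire in $k$. Here $j!\,m_j(x,\zeta)=u_q(x)$ with $q(y)=(\zeta\cdot(y-x))^j$. In particular, $m_j$ is a homogeneous polynomial of degree $j$ in $\zeta$, and
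\begin{equation}\label{eq:mj}
m_0=1,\qquad m_1=0,\qquad |m_j|\le2^j/j!,\qquad m=1\ \text{ outside }B.
\end{equation}
The equation for $m$ is $(I+H):(\nabla+k\zeta)^{\otimes2}m=0$.

\section{Carleman estimates for holomorphic families}\label{sec:carleman}

Write $x=(z,t)\in\C\times\R^{n-2}$, where $z=\zeta_0\cdot x$. Put
\[
\cT_\delta=\{|z|<2,\ |t|<\delta\},\qquad P=e^{-kz}\Delta e^{kz}=\Delta+2k\zeta_0\cdot\nabla.
\]

\subsection{The free estimate}

Given $R,N,\tau\ge1$, define the weight
\[
\Psi(x,k)=N(5-|z|^2)\Big(R^{-1}+64R^2|t|^2+64\big(|k|/\tau-\tfrac12\big)^2\Big).
\]
Let $\mathcal A=\{\frac14<|k|/\tau<\frac34\}$ and $\mathcal A'=\{\frac38<|k|/\tau<\frac58\}$. In this section,
\[
\|w\|^2=\int_{\mathcal A}\int_{\R^n}|w|^2e^{-2\Psi}\,dx\,dk,
\]
where $dk$ is area measure, and $\|w\|_*$ is the same norm with $\mathcal A\setminus\mathcal A'$ in place of $\mathcal A$. The notation $X\lesssim X'$ means $X\le R^CX'$ with $C=C(n)$.

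\begin{lemma}[Carleman estimate]\label{lem:carleman}
There is $K_0$ such that the following holds if $R\ge K_0$ and $R^{K_0}N\le\tau$. Let $k\mapsto w(\cdot,k)\in H^2(\R^n)$ be holomorphic near $\ol{\mathcal A}$, with support in $\cT_{1/R}$. Then
\begin{equation}\label{eq:carleman}
\tau\sqrt N\,\|w\|+\sqrt\tau\,\|\nabla w\|+N^{-1/2}\|\nabla^2w\|\lesssim\|Pw\|+\|\nabla^2w\|_*.
\end{equation}
\end{lemma}

\begin{proof}
On $\cT_{1/R}\times\mathcal A$, the $x$-derivatives of $\Psi$ of orders one to four are $\lesssim N$, and $-\Delta_z\Psi\ge4N/R$. Integration by parts gives
\begin{equation}\label{eq:interp}
\|\nabla w\|\lesssim\big(\|w\|\,\|\nabla^2w\|\big)^{1/2}+N\|w\|.
\end{equation}

\emph{Step 1: an estimate for fixed $k$.}
Put $\varphi=\Psi+\Real(kz)$, $v=e^{-\Psi}w$, and $V=e^{i\Imag(kz)}v$. Then $|e^{-\Psi}Pw|=|(S+T)V|$, where $S=\Delta+|\nabla\varphi|^2$ is symmetric and $T=2\nabla\varphi\cdot\nabla+\Delta\varphi$ is antisymmetric. Therefore $\int|e^{-\Psi}Pw|^2dx$ is at least
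\[
\int[S,T]V\,\ol V\,dx=\int\Big(-4\Psi''(\nabla V,\nabla\ol V)-4\Psi''(\nabla\varphi,\nabla\varphi)|V|^2+(\Delta^2\Psi)|V|^2\Big)dx.
\]
Write $k\zeta_0=a+ib$. Then $\nabla\varphi=a+\nabla\Psi$ and $\nabla V=e^{i\Imag(kz)}(ibv+\nabla v)$. The vectors $a,b$ are orthogonal, have length $|k|$, and span the $z$-plane. So the integrand equals
\[
-4|k|^2(\Delta_z\Psi)|v|^2\ \ge\ \tau^2NR^{-1}|v|^2,
\]
up to an error $\lesssim N(\tau|v||\nabla v|+\tau N|v|^2+|\nabla v|^2)$. We integrate in $k$, use Young's inequality, and absorb terms by means of $N\le R^{-K_0}\tau$. This gives
\begin{equation}\label{eq:step1}
\tau\|w\|\lesssim N^{-1/2}\|Pw\|+\|\nabla w\|.
\end{equation}

\emph{Step 2: division in $k$.}
Let $p(k)=p_0+kp_1$, and let $f$ be holomorphic on the disc $|k-k_0|<r$. The circles about $k_0$ on which $|p|\ge c(|p(k_0)|+r|p_1|)$ have radii filling at least half of the interval $(r/2,r)$. The circular means of $|f|^2$ increase with the radius. Hence
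\begin{equation}\label{eq:division}
\big(|p(k_0)|+r|p_1|\big)^2\int_{|k-k_0|<r/2}|f|^2\,dk\le C\int_{|k-k_0|<r}|pf|^2\,dk.
\end{equation}

Put $\omega=(R\sqrt N)^{-1}$ and $r=\omega\tau$. Take a partition of unity $(\chi_\nu)$ in $x$, subordinate to balls of radius $\omega$ with bounded overlap, with $|\nabla^j\chi_\nu|\le C\omega^{-j}$. Cover $\mathcal A'$ by discs of radius $r/2$ whose doubles lie in $\mathcal A$ and have bounded overlap. The second derivatives of $\Psi$ in $(x,k/\tau)$ are $O(NR^2)$. Thus, on the product of one ball and one doubled disc,
\[
\Psi=\Psi_0+\beta\cdot x+\Real(\gamma k)+O(1),\qquad|\beta|\lesssim N,
\]
with constants $\Psi_0,\beta,\gamma$. The Fourier transform in $x$ of $e^{-\Psi_0-\beta\cdot x-\gamma k}\chi_\nu w$ is holomorphic in $k$. After this conjugation, $P$ becomes multiplication by $p_0+kp_1$, where
\[
p_0=(i\xi+\beta)\cdot(i\xi+\beta),\qquad p_1=2\zeta_0\cdot(i\xi+\beta).
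\]
A second derivative becomes a multiplier of modulus at most
\[
|\xi|^2+|\beta|^2\le|p_0|+2|\beta|^2\le\omega^{-1}\big(|p(k_0)|+r|p_1|\big)+2|\beta|^2.
\]
We apply \eqref{eq:division} for each $\xi$, use Plancherel's theorem, and sum over the balls and discs. Since $|[P,\chi_\nu]w|\lesssim\sqrt N(|\nabla w|+\tau|w|)$, we obtain
\begin{equation}\label{eq:step2}
\|\nabla^2w\|\lesssim\sqrt N\|Pw\|+N\tau\|w\|+N\|\nabla w\|+\|\nabla^2w\|_*.
\end{equation}

\emph{Step 3: conclusion.}
By \eqref{eq:interp} and Young's inequality, \eqref{eq:step1} and \eqref{eq:step2} become
\begin{gather*}
\tau\|w\|\lesssim N^{-1/2}\|Pw\|+\tau^{-1}\|\nabla^2w\|,\\
\|\nabla^2w\|\lesssim\sqrt N\|Pw\|+N\tau\|w\|+\|\nabla^2w\|_*.
\end{gather*}
Insert the second inequality into the first, and absorb the term $N\|w\|$. This bounds the first and third terms of \eqref{eq:carleman}. The second term is bounded by \eqref{eq:interp}.
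\end{proof}

\subsection{Bounds in a thin tube}

We use the following hypothesis, with parameters $\delta$, $\tau$, $N$, and $N_*$.

\begin{itemize}
\item[(T)] The functions $U_k$, $|k|\le\tau$, depend holomorphically on $k$ and solve one fixed $\tau^{-1/2-\sigma}$-equation in $\cT_\delta$. We have $\log\tau\le N_*\le N$, and $m=e^{-kz}U_k$ satisfies
\[
|m|\le e^N\ \text{ in }\cT_\delta,\qquad|m|\le e^{N_*}\ \text{ in }\cT_\delta\cap\{|z|>1\}.
\]
In addition, one of the following holds:
\begin{itemize}
\item[(a)] $N_*\ge\tau^{1-\sigma}$;
\item[(b)] $b_1=0$, $b_0=0$, and, for some $\lambda\ge\tau^{1-\sigma/4}$, we have $\langle H\rangle_\lambda\le\tau^{-1-\sigma}$ wherever this quantity is defined.
\end{itemize}
\end{itemize}
This hypothesis is preserved when $\tau$ is decreased.

\begin{lemma}[One improvement]\label{lem:onestep}
There are $K$ and $C_0\ge1$ such that, if $R\ge K$, $R^KN\le\tau$, and \textup{(T)} holds with $\delta=1/R$, then
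\[
|m|\le\exp\big(C_0(N/R+N_*)\big)\quad\text{for }t=0,\ |z|<2,\ |k|\le\tau/2.
\]
\end{lemma}

\begin{proof}
Replacing $N$ by $N+RN_*$, we may assume that $N\ge RN_*$, at the cost of increasing $K$ by $2$. We take $K$ so large that all the factors $R^C$ below are at most $\tau^{\sigma/4}$. Put $\eps=\tau^{-1/2-\sigma}$.

Let $w=\chi m$, where $\chi=1$ on $\{|z|\le3/2,\ |t|\le1/(3R)\}$ and $\chi$ is supported in $\{|z|<7/4,\ |t|<1/(2R)\}$. We have $|m|e^{-\Psi}\le1$ whenever $|z|>1$, or $|t|\ge1/(4R)$, or $k\in\mathcal A\setminus\mathcal A'$. The functions $\Psi$ and $kz$ vary by $O(1)$ on balls of radius $1/\tau$. Hence \eqref{eq:interior} gives
\begin{equation}\label{eq:Pw}
Pw=-H:(\nabla+k\zeta_0)^{\otimes2}w-b_1\cdot(\nabla+k\zeta_0)w-b_0w+f,
\end{equation}
with $\|f\|+\|\nabla^2w\|_*\le\tau^C$. In particular,
\[
\|Pw\|\le C\eps\big(\tau^2\|w\|+\tau\|\nabla w\|+\|\nabla^2w\|\big)+\tau^C.
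\]
Since $\eps\sqrt\tau=\tau^{-\sigma}$ and $N\le\tau$, the two derivative terms can be absorbed in \eqref{eq:carleman}. Thus
\begin{equation}\label{eq:absorbed}
\tau\sqrt N\|w\|+N^{-1/2}\|\nabla^2w\|\lesssim\eps\tau^2\|w\|+\tau^C.
\end{equation}
We claim that $\|w\|\le\tau^C$. If $N\ge\tau^{1-\sigma}$, then $\eps\tau^2\le\tau^{-\sigma/2}\tau\sqrt N$, and the claim follows from \eqref{eq:absorbed}.

Suppose that $N<\tau^{1-\sigma}$. Then (b) holds. Put $\eps_1=\tau^{-1-\sigma}$ and $\bar w=\varrho_\lambda*w$. The function $\bar w$ is holomorphic in $k$ and supported in $\cT_{1/R}$. Since $NR\le\lambda$, the weight $\Psi$ varies by $O(1)$ on balls of radius $1/\lambda$. Taylor's formula with integral remainder and Minkowski's inequality give
\begin{align*}
\|w-\bar w\|&\le C\lambda^{-2}\|\nabla^2w\|,\\
\|\varrho_\lambda*(Hw)\|&\le C\eps_1\big(\|w\|+\lambda^{-1}\|\nabla w\|\big)+C\eps\lambda^{-2}\|\nabla^2w\|,\\
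\|\varrho_\lambda*(H\nabla w)\|&\le C\eps_1\|\nabla w\|+C\eps\lambda^{-1}\|\nabla^2w\|.
\end{align*}
We convolve \eqref{eq:Pw} with $\varrho_\lambda$ and use \eqref{eq:interp}, the bound $\tau/\lambda\le\tau^{\sigma/4}$, and then \eqref{eq:absorbed}. This yields
\begin{align*}
\|P\bar w\|&\lesssim\tau^{\sigma/2}\big(\eps_1\tau^2\|w\|+\eps\|\nabla^2w\|\big)+\tau^C\\
&\lesssim\tau^{\sigma/2}\big(\eps_1+\eps^2\sqrt N\big)\tau^2\|w\|+\tau^C.
\end{align*}
Applying Lemma~\ref{lem:carleman} to $\bar w$, we find
\begin{align*}
\|w\|\le\|\bar w\|+\|w-\bar w\|&\lesssim\tau^{\sigma/2}\big(\eps_1\tau+\eps^2\tau+\eps\sqrt N\big)\|w\|+\tau^C\\
&\lesssim\tau^{-\sigma/2}\|w\|+\tau^C.
\end{align*}
This proves the claim.

Finally, let $|z|\le1$, $t=0$, and $|k|=\tau/2$. Within distance $1/\tau$ in $x$ and distance $1$ in $k$ of this point, $\Psi\le5N/R+C$. The mean value inequality in $k$ and \eqref{eq:interior} give $|m|\le\tau^Ce^{5N/R}$ at the point. Since $N_*\ge\log\tau$, the maximum principle in $k$ completes the proof.
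\end{proof}

\begin{proposition}[Tube estimate]\label{prop:tube}
There are $K_1$ and $\delta_0>0$ such that, if \textup{(T)} holds with $\delta\le\delta_0$ and $N\le\delta^{K_1}\tau$, then
\[
|m|\le e^{CN_*}\quad\text{for }t=0,\ |z|<2,\ |k|\le\tau\big(\log(\tau/N_*)\big)^{-C}.
\]
\end{proposition}

\begin{proof}
Let $K_1=2K$ and $N_0=N$. Define
\[
\tau_i=2^{-i}\tau,\qquad R_i=(\tau_i/N_i)^{1/K},\qquad N_{i+1}=C_0(N_i/R_i+N_*).
\]
Then $R_0\ge\delta^{-2}$. Apply Lemma~\ref{lem:onestep} to all translates in $t$ of $\cT_{1/R_i}$ that fit in the current tube. This passes from $(\tau_i,N_i)$ to $(\tau_{i+1},N_{i+1})$ and reduces the radius of the tube by $1/R_i$.

We stop after the first step at which $N_i<R_iN_*$, so that $N_{i+1}\le2C_0N_*$. At all earlier steps, $R_{i+1}^K\ge R_i^{K+1}/(4C_0)$. If $\delta_0$ is small, this gives $R_{i+1}\ge R_i^{1+1/(2K)}\ge2R_i$. Hence the total loss of radius is at most $2\delta^2<\delta$. Since $R_i^K\le\tau/N_*$, there are at most $C\log\log(\tau/N_*)$ steps.
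\end{proof}

\section{Propagation of estimates from the exterior}\label{sec:prop}

\subsection{Removing a small ball}

For $r>0$, let $\cB_r=\{X\in\R^n:|X|^2<-rX_n\}$. This is a ball of diameter $r$ with the origin on its boundary.

We use the classical Carleman estimate \cite[Theorem~8.3.1]{Hor63} in the following form. Suppose that $\varphi$ is smooth near a compact set, that $\nabla\varphi\ne0$ there, and that the trace of $\nabla^2\varphi$ on every two-dimensional plane is negative. Then, for large $\tau$ and every $w\in H^2$ supported in that set,
\begin{equation}\label{eq:hormander}
\sum_{j\le2}\tau^{3/2-j}\|e^{-\tau\varphi}\nabla^jw\|_{L^2}\le C_\varphi\|e^{-\tau\varphi}\Delta w\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:ball}
For every $\eta\in(0,1)$ there are $\theta\in(0,1/100)$ and $\tau_\eta$ with the following property. Let $\tau\ge\tau_\eta$, let $a$ be a unit vector, and let $U$ solve a $\tau^{-1/2-\sigma}$-equation in $\cD=\cB_1\cap\{|X|>\theta\}$. Suppose that
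\[
|U|\le e^{2\tau}\ \text{ in }\cD,\qquad|U|\le e^{\tau(a\cdot X+\eta/3)}\ \text{ in }\cD\setminus\cB_{1/2}.
\]
Then $|U|\le e^{\tau(a\cdot X+\eta)}$ in $\cB_{0.85}\cap\{|X|>1/8\}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eta$. Choose $\beta\in(0,1/100)$ with $8(2^\beta-16^{-\beta})<\eta/3$, and put $r=(8\beta)^{1/(1-\beta)}$. Choose $\theta<r/10$ with $(5\theta)^\beta\le1/2$. Take $v\perp a$ with $|v|=\theta$, and set
\[
\varphi_\pm(X)=a\cdot X+8\big(2^\beta-|X\mp v|^\beta\big).
\]
For $|X|\le1$ we have $\varphi_\pm\ge a\cdot X$. Moreover, $\varphi_\pm\ge3$ for $|X|\le4\theta$, and $\varphi_\pm\le a\cdot X+\eta/3$ for $|X|\ge1/8$.

The trace of $\nabla^2|X|^\beta$ on any plane is at least $\beta^2|X|^{\beta-2}$. The only critical point of $\varphi_\pm$ is $X_\pm=ra\pm v$, and $\varphi_\mp<\varphi_\pm$ at $X_\pm$. We can therefore use each weight to cover the critical point of the other, as in \cite{Bur98}. Choose smooth functions $\chi_\pm$ that vanish near $X_\pm$ and equal $1$ outside disjoint balls about $X_\pm$, on which $\varphi_\mp\le\varphi_\pm-c$. Choose $\chi\in C_c^\infty(\cD\cap\{|X|>2\theta\})$ equal to $1$ on $\cB_{0.9}\cap\{|X|>3\theta\}$.

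Let $E_\pm$ be the left-hand side of \eqref{eq:hormander} for $\varphi_\pm$ and $w=\chi_\pm\chi U$. By rotation invariance, the constants do not depend on $a$. Near the support of $\nabla\chi$, we have $|U|e^{-\tau\varphi_\pm}\le e^{\eta\tau/3}$. Thus \eqref{eq:hormander} and \eqref{eq:interior} give
\[
E_\pm\le C\tau^{-\sigma}E_\pm+\tau^Ce^{-c\tau}E_\mp+\tau^Ce^{\eta\tau/3}.
\]
For large $\tau$, it follows that $E_++E_-\le\tau^Ce^{\eta\tau/3}$. Near every point, one of $\chi_\pm$ equals $1$. Another application of \eqref{eq:interior} proves the lemma.
\end{proof}

\subsection{Propagation of locality}

For the rest of this section and in Section~\ref{sec:freq}, we assume the hypotheses of Theorem~\ref{thm:local}. We say that $\mathrm L(s,\rho,D)$ holds if
\[
|u_q(x)|\le e^{\rho D}\sup_{B(x,\rho)}|q|
\]
whenever $x_n\ge s$ and $q$ is a harmonic polynomial of degree at most $D$. By (U1), the property $\mathrm L(1,\rho,D)$ always holds.

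\begin{lemma}[One step inward]\label{lem:inward}
There are $\theta,\rho_0>0$ with the following property. Let $0<s_*<s\le1$ and $d=\theta(s-s_*)$. Suppose that
\[
0<\rho\le\min\{\rho_0,d\},\qquad D^\sigma\ge\rho^{-20},\qquad|H|\le D^{-1/2-2\sigma}\ \text{ on }\{x_n\ge s_*\}.
\]
Then $\mathrm L(s,\rho^{13},\rho^{-10}D)$ implies $\mathrm L(s-d/10,\rho,D)$.
\end{lemma}

\begin{proof}
We shall fix $\eta$ in Step 3 from the geometry and Proposition~\ref{prop:tube}. The number $\theta$ is then given by Lemma~\ref{lem:ball}, and $\rho_0$ is chosen last. It suffices to consider a point $x^*\in B$ with $s-d/10\le x^*_n<s$. Put
\[
\tau=\rho^{-7}D,\qquad N_*=\rho^2D,\qquad D_1=\rho^{-3}D,\qquad D_2=\rho^{-10}D.
\]

\emph{Step 1: the Kelvin transform.}
Let $x^0$ be the point vertically above $x^*$ at height $s+2d$. Define
\[
\iota(x)=\frac{d\,(x-x^0)}{|x-x^0|^2},\qquad\cK F(x)=|\iota(x)|^{n-2}F(\iota(x)).
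\]
The transform $\cK$ preserves harmonicity. The map $\iota$ sends $\{x_n<s\}$ onto $\cB_{1/2}$ and $\{x_n<s+d\}$ onto $\cB_1$. Moreover, $X^*=\iota(x^*)=-ye_n$ with $1/2.1\le y\le1/2$.

Let $\cD$ be as in Lemma~\ref{lem:ball}. Then $\iota^{-1}(\cD)\subset\{x_n>s_*\}$. By scale invariance, $\cK^{-1}$ turns our equation into an equation on $\cD$ whose perturbation coefficients are at most $C_\theta D^{-1/2-2\sigma}$. This is at most $\tau^{-1/2-\sigma}$, because $\tau\le D^{1+\sigma/2}$ and $D$ is large.

Let $E=\{|x|\le5,\ x_n\le s+5d/4\}$. For every harmonic polynomial $p$ of degree at most $D_2$, the hypothesis $\mathrm L(s,\rho^{13},D_2)$, together with (U1) and (U2), gives
\begin{equation}\label{eq:apriori}
|u_p|\le e^{\rho^3D}\sup_E|p|\quad\text{on }\iota^{-1}(\cD).
\end{equation}
Let $\cG$ be the ball of radius $200/d$ whose highest point is $(s+3d/2)e_n$. Then $E\subset\cG$ is at distance at least $d/8$ from $\p\cG$, and $cd^2\le|\iota|\le2$ on $\cG$. The image $\iota(\cG)$ is a ball, and $\iota(E)$ is at distance at least $cd^2$ from its boundary. So the first estimate in \eqref{eq:taylor} applies with $\gamma=c\rho^2$ to both pairs $E\subset\cG$ and $\iota(E)\subset\iota(\cG)$.

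Let $T$ denote the Taylor polynomial of degree at most $D_2$ at the center of $\cG$. For $F$ harmonic on $\R^n$, define
\[
\cU F=\cK^{-1}u_{T\cK F}\quad\text{on }\cD.
\]
This is a solution of the transformed equation, and it depends linearly and continuously on $F$.

\emph{Step 2: a weak bound for exponentials.}
Let $F=e^{k\zeta\cdot X}$, where $|k|\le\tau$ and $\zeta\in\cZ$. Since $\rho^2D_2=\tau/\rho$, estimate \eqref{eq:taylor} gives $|T\cK F-\cK F|\le e^{-2\tau}$ on $E$. On $E$, we also have $|\iota|\le4/3$ and $|\nabla\iota|\le C/d$. Thus \eqref{eq:apriori} gives $|\cU F|\le e^{2\tau}$ on $\cD$. On $\cD\setminus\cB_{1/2}$, the hypothesis $\mathrm L(s,\rho^{13},D_2)$ applies directly and gives
\[
|\cU F|\le Ce^{\rho^3D}\big(e^{C\tau\rho^{12}}|F|+e^{-2\tau}\big)\le e^{N_*}|F|.
\]
We have $N_*=\rho^9\tau\le\eta\tau/3$. Lemma~\ref{lem:ball} for $|k|=\tau$, followed by the maximum principle in $k$, yields
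\[
|\cU F|\le e^{\eta\tau}|F|\quad\text{on }\cB_{0.85}\cap\{|X|>1/8\}.
\]

\emph{Step 3: improvement in tubes.}
Consider the closed two-dimensional disc of radius $1/3$ centered at $X^*$ and parallel to $e_1,e_2$. It lies in $\cB_{0.85}\cap\{|X|>1/8\}$. Its points at distance at least $1/6$ from $X^*$ lie outside $\ol{\cB_{1/2}}$. Hence there is a fixed $\delta_1\le\delta_0$ such that, for each $\zeta\in\cZ_{\delta_1}$, the same two properties hold for the copy of $\frac16\cT_{\delta_1}$ centered at $X^*$ whose central plane is parallel to $\Real\zeta$ and $\Imag\zeta$.

We fix $\eta=\delta_1^{K_1}/6$. After dilation by $6$, hypothesis (T) holds in this tube with frequency $\tau/6$ and $N=\eta\tau$. Alternative (a) holds because $\rho^9\tau\ge\tau^{1-\sigma}$. Proposition~\ref{prop:tube} gives
\[
|\cU F(X^*)|\le e^{CN_*}|F(X^*)|\quad\text{for }|k|\le\rho\tau,\ \zeta\in\cZ_{\delta_1}.
\]
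Since $D_1/(\rho\tau)=\rho^3$, Lemma~\ref{lem:directions}(ii) now shows that
\begin{equation}\label{eq:kelvinlocal}
|\cU F(X^*)|\le e^{CN_*}\sup_{B(X^*,\rho^2)}|F|
\end{equation}
for every harmonic polynomial $F$ of degree at most $D_1$.

\emph{Step 4: return to the original variables.}
Let $q$ be a harmonic polynomial of degree at most $D$ with $\sup_{B(x^*,\rho)}|q|=1$. By \eqref{eq:taylor}, we have $|q|\le\rho^{-3D}$ on $\cG$, and so $|\cK^{-1}q|\le\rho^{-4D}$ on $\iota(\cG)$. Let $F$ be the Taylor polynomial of $\cK^{-1}q$ of degree at most $D_1$ at the center of $\iota(\cG)$.

Since $\rho^2D_1=D/\rho$, estimate \eqref{eq:taylor} gives $|F-\cK^{-1}q|\le e^{-2D}$ on $\iota(E)$, and $|F|\le C2^{D_1}\rho^{-4D}$ on $\iota(\cG)$. Since $\rho^2D_2=\rho^{-5}D_1$, it also gives $|T\cK F-\cK F|\le e^{-2D}$ on $E$. Consequently,
\[
|q-T\cK F|\le e^{-D}\ \text{ on }E,\qquad|F|\le C\ \text{ on }B(X^*,\rho^2).
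\]
We apply \eqref{eq:apriori} to $q-T\cK F$ and use \eqref{eq:kelvinlocal}. This gives
\[
|u_q(x^*)|\le e^{\rho^3D-D}+Ce^{C\rho^2D}\le e^{\rho D}.\qedhere
\]
\end{proof}

\subsection{Bounds in a larger frequency range}

\begin{proposition}\label{prop:growth}
There are $\gamma\in(0,1/2)$ and $C_1>0$ with the following property. Let $\tau$ be large, $\delta=(\log\tau)^{-\gamma}$, and $0<s_*\le1/2$. Suppose that, for some $\lambda\ge\tau^{1-\sigma/8}$,
\begin{equation}\label{eq:Hsmall}
|H|\le\tau^{-1/2-3\sigma},\qquad\langle H\rangle_\lambda\le\tau^{-1-6\sigma}
\end{equation}
on $\{x_n\ge s_*\}$. Then $|m|\le\tau^{C_1}$ for $x_n\ge s_*+2\delta$, $|k|\le\tau^{1+\sigma/16}$, and $\zeta\in\cZ$.
\end{proposition}

\begin{proof}
Put $\tau_1=\tau^{1+\sigma/8}$, $D=8\tau_1$, and $\rho=1/\log\tau$. Let
\[
s_i=s_*+(1-\theta/10)^i(1-s_*),
\]
and let $J$ be the first index with $s_J\le s_*+\delta$. Then $J\le C\log(1/\delta)$, so $13^J\le(\log\tau)^{1/2}$ if $\gamma$ is small. Starting from $(\rho^{(J)},D^{(J)})=(\rho,D)$, define
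\[
\rho^{(i-1)}=(\rho^{(i)})^{13},\qquad D^{(i-1)}=(\rho^{(i)})^{-10}D^{(i)}.
\]
Both $1/\rho^{(i)}$ and $D^{(i)}/D$ are at most $\rho^{-13^J}$, which is $\tau^{o(1)}$ as $\tau\to\infty$. Also $\rho\le\theta\delta$, and $(1+\sigma/8)(\frac12+2\sigma)<\frac12+3\sigma$. Hence Lemma~\ref{lem:inward} passes from $\mathrm L(s_{i-1},\rho^{(i-1)},D^{(i-1)})$ to $\mathrm L(s_i,\rho^{(i)},D^{(i)})$ for each $1\le i\le J$. Since $s_0=1$, we conclude that $\mathrm L(s_*+\delta,\rho,D)$ holds.

It follows that $|m_j|\le e^{\rho D}\rho^j/j!$ for $j\le D$ and $x_n\ge s_*+\delta$. Using \eqref{eq:mj} for $j>D$, we obtain
\[
|m|\le e^{10\rho\tau_1}\quad\text{for }x_n\ge s_*+\delta,\ |k|\le\tau_1.
\]

Let $x\in B$ with $x_n\ge s_*+2\delta$, and let $\zeta\in\cZ_{\delta/10}$. Consider the plane through $x$ parallel to $\Real\zeta$ and $\Imag\zeta$. Place a copy of $\cT_{\delta/2}$ along this plane, centered at its point closest to the origin. This tube lies in $\{x_n\ge s_*+\delta\}$. Its part $|z|>1$ lies outside $B$, where $m=1$. Thus (T) holds with frequency $\tau_1$, with $N=10\rho\tau_1$ and $N_*=\log\tau_1$. Alternative (b) holds by \eqref{eq:Hsmall}, since $\tau^{1-\sigma/8}\ge\tau_1^{1-\sigma/4}$. If $\gamma K_1\le1/2$, then $N\le(\delta/2)^{K_1}\tau_1$. Proposition~\ref{prop:tube} gives $|m(x,k,\zeta)|\le\tau^C$ for $|k|\le\tau_1(\log\tau)^{-C}$. Lemma~\ref{lem:directions}(ii) extends this to all $\zeta\in\cZ$, with a further logarithmic loss in the range of $k$.
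\end{proof}

\section{Frequency splitting and proof of the local theorem}\label{sec:freq}

\subsection{A Korn type estimate}

Let $V_j$ be the finite-dimensional space of restrictions to $\cZ$ of homogeneous polynomials of degree $j$. The operator $\zeta\cdot\nabla$ maps $V_j$-valued functions of $x$ to $V_{j+1}$-valued functions.

\begin{lemma}\label{lem:korn}
Let $l\ge1$, $0<\beta<1$, and $0<\delta\le1/2$. If $f$ is a smooth $V_j$-valued function on $\{x_n\ge s\}$ which vanishes for $|x|\ge2$, then
\[
\|f\|_{C^{l,\beta}(\{x_n\ge s+\delta\})}\le\delta^{-C}\|\zeta\cdot\nabla f\|_{C^{l-1,\beta}(\{x_n\ge s\})},\qquad C=C(n,j,l,\beta).
\]
\end{lemma}

\begin{proof}
Let $x_n\ge s+\delta/2$, $|x|\le2$, and $\zeta\in\cZ_{\delta/10}$. The plane through $x$ parallel to $\Real\zeta$ and $\Imag\zeta$ meets $B(0,2)$ inside $\{x_n\ge s\}$. On this plane, $\zeta\cdot\nabla$ is twice the Cauchy--Riemann operator. The Cauchy--Pompeiu formula gives $|f(x,\zeta)|\le C\sup|\zeta\cdot\nabla f|$. By Lemma~\ref{lem:directions}(i), the same holds for all $\zeta\in\cZ$ with the constant $\delta^{-C}$.

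For real $\xi\ne0$, the function $\zeta\cdot\xi$ is nonzero on a dense subset of $\cZ$. So the constant coefficient operator $\zeta\cdot\nabla$ has injective symbol. The interior Schauder estimate for such operators, which follows from that for elliptic systems \cite{DN55}, completes the proof.
\end{proof}

\subsection{Low and high frequencies of the perturbation}

When $m$ has no zeros for $|k|\le\tau$, we put $\phi=\log m$, with $\phi=0$ at $k=0$. By \eqref{eq:mj}, $\phi=\sum_{j\ge2}k^j\phi_j$, where $\phi_j$ takes values in $V_j$ and vanishes outside $B$. All bounds below are uniform in $\zeta\in\cZ$.

\begin{lemma}[Quadratic improvement]\label{lem:quadratic}
Fix $0<\mu<1/2$, and allow constants to depend on $\mu$. Let $\tau$ be large, $\lambda=\tau^{1-\mu}$, $(\log\tau)^{-2}\le\delta\le1/2$, and $\tau^{-\alpha}\le\eps\le1$. Suppose that, for $x_n\ge s>0$ and $|k|\le\tau$, the function $m$ has no zeros and
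\[
|H|\le\eps,\qquad|\nabla\phi|\le\eps\tau.
\]
Put $\eps_1=\tau^\mu\eps^2$ and $\eps_2=\eps_1+\lambda^{-\alpha}$. Then, for $x_n\ge s+\delta$ and $|k|\le\lambda$,
\[
\langle H\rangle_\lambda\le C\eps_1,\qquad|H|\le C\eps_2,\qquad|\nabla\phi|\le C\eps_2\lambda,\qquad|\phi|\le C(\eps_1\lambda+\eps_2).
\]
\end{lemma}

\begin{proof}
We shrink the half-space a bounded number of times, each time by a fixed fraction of $\delta$, without further comment.

On $B(x^0,1/\tau)$, the function $\tilde m=m/m(x^0)-1$ is $O(\eps)$ and solves
\[
(I+H):(\nabla+k\zeta)^{\otimes2}\tilde m=-k^2H\zeta\cdot\zeta.
\]
The Schauder estimate at scale $1/\tau$ and the bound $\tau^{-\alpha}\le\eps$ give $|\nabla^2\phi|\le C\eps\tau^2$. The equation for $\phi$ is
\[
\Delta\phi+2k\zeta\cdot\nabla\phi+k^2H\zeta\cdot\zeta=-Q,
\]
where $Q=H:\nabla^2\phi+2kH\zeta\cdot\nabla\phi+(I+H)\nabla\phi\cdot\nabla\phi$. Thus $|Q|\le C\eps^2\tau^2$. Write $Q=\sum k^jQ_j$. Cauchy's estimates give
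\[
|\nabla\phi_j|\le\eps\tau^{1-j},\qquad|Q_j|\le C\eps^2\tau^{2-j}.
\]
Comparing powers of $k$, we obtain
\begin{equation}\label{eq:recursion}
\Delta\phi_2+H\zeta\cdot\zeta=-Q_2,\qquad\Delta\phi_{j+1}+2\zeta\cdot\nabla\phi_j=-Q_{j+1}\quad(j\ge2).
\end{equation}

\emph{Low frequencies.}
Let a bar denote convolution with any one of $\varrho^0_\lambda,\dots,\varrho^n_\lambda$. Fix an integer $J\ge1+3/\mu$, so that $(\lambda/\tau)^{J-1}\le\tau^{-3}$, and put $\beta=\mu/2$. We convolve \eqref{eq:recursion} and apply Lemma~\ref{lem:korn} successively to $\bar\phi_j,\dots,\bar\phi_{J-1}$. For $2\le j\le J$ and $l=1,2$, this gives
\begin{equation}\label{eq:low}
\begin{aligned}
\|\bar\phi_j\|_{C^l}&\le\delta^{-C}\Big(\|\bar\phi_J\|_{C^{l+J-j,\beta}}+\sum_{i=j+1}^J\|\bar Q_i\|_{C^{l+i-j-2,\beta}}\Big)\\
&\le C\delta^{-C}\lambda^{l-j+\beta}\big((\lambda/\tau)^{J-1}+\eps^2\big)\le\eps_1\lambda^{l-j}.
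\end{aligned}
\end{equation}
The first equation in \eqref{eq:recursion} now yields $|\bar H\zeta\cdot\zeta|\le C\eps_1$. A real symmetric trace free matrix is determined by its quadratic form on $\cZ$. Hence $\langle H\rangle_\lambda\le C\eps_1$.

\emph{High frequencies.}
From now on, the bar refers to $\varrho_\lambda$. H\"older continuity gives $|H-\bar H|\le C\lambda^{-\alpha}$, so $|H|\le C\eps_2$. Since $\varrho$ is radial, $f-\bar f$ is the convolution of $\Delta f$ with a kernel supported in $B(0,1/\lambda)$ whose gradient has $L^1$ norm $C/\lambda$. Thus
\[
|\nabla(f-\bar f)|\le C\lambda^{-1}\sup|\Delta f|.
\]
Together with \eqref{eq:recursion} and \eqref{eq:low}, this gives, by induction on $2\le j\le J$,
\[
|\Delta\phi_j|\le C\eps_2\lambda^{2-j},\qquad|\nabla\phi_j|\le C\eps_2\lambda^{1-j}.
\]
It follows that $|\phi_j|\le|\bar\phi_j|+C\eps_2\lambda^{-j}\le\eps_1\lambda^{1-j}+C\eps_2\lambda^{-j}$. Finally, $\sum_{j>J}\lambda^j|\nabla\phi_j|\le C\tau^{-2}$. The same bound holds with $|\phi_j|$ in place of $|\nabla\phi_j|$, because $\phi_j=0$ outside $B$. Summing over $j$ proves the lemma.
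\end{proof}

We say that $\mathrm P(s,\tau)$ holds if $|m-1|\le1/2$ for $x_n\ge s$, $|k|\le\tau$, and $\zeta\in\cZ$.

\begin{proposition}\label{prop:small}
Let $0<\kappa\le\sigma/8$, let $\tau$ be large depending on $\kappa$, and let $1/\log\tau\le\delta\le1/2$. If $\mathrm P(s,\tau)$ holds, then there is $\lambda\ge\tau^{1-\kappa}$ such that, on $\{x_n\ge s+\delta\}$, the bounds \eqref{eq:Hsmall} hold and
\[
|m-1|\le\tau^{-\sigma}\quad\text{for }|k|\le\lambda.
\]
\end{proposition}

\begin{proof}
We again shrink the half-space a bounded number of times. Interior estimates give $|\nabla\phi|\le C\tau$ for $|k|\le\tau$. By Schwarz's lemma, $|\nabla\phi|\le C|k|^2/\tau$. Next, $|m_2|\le\tau^{-2}$ and
\[
(I+H):\nabla^2m_2=-H\zeta\cdot\zeta.
\]
The Schauder estimate gives $\|m_2\|_{C^{2,\alpha}}\le\delta^{-C}$. Interpolation at the scale $\tau^{-3/4}$ then gives $|\nabla^2m_2|\le\tau^{-1/3}$, and so $|H|\le C\tau^{-1/3}$.

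Thus, for small $\mu$, the hypotheses of Lemma~\ref{lem:quadratic} hold at frequency $\tau^{1-4\mu}$ with $\eps=\tau^{-3\mu}$. Each application of that lemma reduces the frequency by a factor at most $\tau^\mu$. As long as $\eps\le\tau^{-3\mu}$, it replaces $\eps$ by $\max\{\eps^{3/2},C\lambda^{-\alpha}\}$, where $\lambda$ is the new frequency. After $J_\mu\le C\log(1/\mu)$ applications, we have $\eps\le C\lambda^{-\alpha}$.

Choose $\mu$ so small that $(J_\mu+5)\mu\le\kappa$, and apply the lemma once more. The final frequency satisfies $\tau^{1-\kappa}\le\lambda\le\tau$. Since $\alpha=\frac12+4\sigma$, we have
\[
\eps_1\le C\tau^{\mu-2\alpha(1-\kappa)}\le\tau^{-1-7\sigma},\qquad\eps_2\le C\tau^{-\alpha(1-\kappa)}\le\tau^{-1/2-7\sigma/2}.
\]
The conclusions now follow from those of Lemma~\ref{lem:quadratic}.
\end{proof}

\subsection{Proof of the local theorem}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
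Let $\gamma$ and $C_1$ be as in Proposition~\ref{prop:growth}. Put
\[
\vartheta=\frac{\sigma}{2(C_1+\sigma)},\qquad\kappa=\frac{\vartheta\sigma}{32}.
\]
Suppose that $\mathrm P(s,\tau)$ holds with $\tau$ large. Let $\delta=(\log\tau)^{-\gamma}$, and assume that $s+\delta\le1/2$. Propositions~\ref{prop:small} and \ref{prop:growth} show that, for $x_n\ge s+3\delta$,
\[
|m-1|\le\tau^{-\sigma}\ \text{ if }|k|\le\tau^{1-\kappa},\qquad|m-1|\le2\tau^{C_1}\ \text{ if }|k|\le\tau^{1+\sigma/16}.
\]
The three circles theorem, with weights $1-\vartheta$ and $\vartheta$, gives $|m-1|\le2\tau^{-\sigma/2}$ for $|k|\le\tau^{1-\kappa+\vartheta\sigma/16}=\tau^{1+\kappa}$. Hence
\begin{equation}\label{eq:iteration}
\mathrm P(s,\tau)\quad\Longrightarrow\quad\mathrm P\big(s+3(\log\tau)^{-\gamma},\ \tau^{1+\kappa}\big).
\end{equation}

Set $\tau_{j+1}=\tau_j^{1+\kappa}$, and fix $\tau_0$ so large that all preceding estimates apply and $3\sum_j(\log\tau_j)^{-\gamma}\le1/4$. We claim that $\mathrm P(1/4,\tau_0)$ holds if $\eps_0$ is small. Indeed, for $h=e^{k\zeta\cdot x}$ with $|k|\le\tau_0$, the functions $u_h-h$ are uniformly bounded and vanish outside $B$. By the Schauder estimate, they are precompact in $C^2_{\mathrm{loc}}(\R^n_+)$. Any limit as $\eps_0\to0$ is harmonic and vanishes outside $B$, so it is zero. This proves the claim.

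Iterating \eqref{eq:iteration} and using Proposition~\ref{prop:small}, we obtain $|H|\le\tau_j^{-1/2}$ on $\{x_n\ge1/2\}$ for every $j$. Thus $H=0$ there.
\end{proof}

\section{Metric rigidity in dimensions $n\ge3$}\label{sec:metric}

Throughout this section, we assume the hypotheses of Theorem~\ref{thm:rough}.

\subsection{Exterior extension and the Green function}

Glue $M$ to $\R^n\setminus\Omega$ along collars, and call the resulting manifold $\widetilde M$. Extend $g$ by $e$ and $Y$ by the identity. The set $\mathcal R$ of regular points of $\widetilde M$ is open, dense, and connected. Since $\Lambda_g=\Lambda_e$, a function that is harmonic near $\ol\Omega$ may be replaced inside $\Omega$ by its $g$-harmonic extension to $M$, and the result is a weak solution across $\p M$. In particular, $Y$ is $g$-harmonic on $\widetilde M$. It is continuous and proper.

Let $G$ be the Green function of $\widetilde M$ that decays at infinity. It is symmetric, positive, continuous off the diagonal, and locally comparable to $\operatorname{dist}(x,y)^{2-n}$ near the diagonal \cite{LSW63}. Let $G_0$ be the Euclidean fundamental solution, and let $\mathcal E$ be the unbounded component of $\R^n\setminus\ol\Omega$. The replacement just described gives $G(x,y)=G_0(x-y)$ for $x,y\in\mathcal E$.

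Consider the open set of points near which $Y$ is a bi-Lipschitz chart with $Y_*g=e$. Let $W$ be its component containing $\mathcal E$. On $W$, solutions are real analytic in the charts given by $Y$, and the fibers of $Y$ are discrete. Analytic continuation, first in $x$ and then in $y$, gives
\begin{equation}\label{eq:green}
G(x,y)=G_0(Y(x)-Y(y))
\end{equation}
for $x,y\in W$ with $Y(x)\ne Y(y)$. Since $G$ is locally bounded off the diagonal, $Y$ is injective on $W$. We identify $W$ with $Y(W)$. In a chart given by $Y$, we write $A=(\det g)^{1/2}g^{-1}$. The coordinate functions are solutions, so $\diver A=0$.

\subsection{Boundary determination at the frontier}

\begin{lemma}\label{lem:frontier}
If $\mathcal R\not\subset W$, then there is $p\in\p W$ with the following properties. Near $p$, the map $Y$ is a bi-Lipschitz chart in which $A$ is $C^{0,\alpha}$. In this chart, $p$ lies on the boundary of a ball $\mathfrak b\subset W$.
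\end{lemma}

\begin{proof}
By connectedness, there is $p\in\p W\cap\mathcal R$. Suppose first that we can choose $p$ so that $g$ is $C^{0,\alpha}$ near $p$. Then $Y$ is $C^{1,\alpha}$ near $p$, and $dY_p$ is an isometry by continuity. This gives the chart.

Otherwise, $p$ lies on an interface $S$, and $\p W\subset S$ near $p$. Then $W$ contains one side of $S$, which we mark by $+$. By the Schauder estimate for transmission problems with piecewise $C^{0,\alpha}$ coefficients \cite{XB13}, the map $Y$ is $C^{1,\alpha}$ up to $S$ from each side. On $S$, the differential $dY_+$ is an isometry, and $dY_-=dY_+$ on $TS$. Let $\nu_\pm$ be the unit normals for the two metrics that point to the side $+$. Continuity of the flux shows that $dY_-(\nu_-)$ is a positive multiple of $dY_+(\nu_+)$. Hence $Y$ is a bi-Lipschitz chart near $p$. In this chart, $A=I$ on one side of the $C^{1,\alpha}$ hypersurface $Y(S)$, and $A$ is $C^{0,\alpha}$ up to it from the other side.

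We show that $A$ has no jump. Place the origin at a point of $Y(S)$, with normal $e_n$ pointing to the side $+$, and let $A_-$ be the limit of $A$ from the other side. The condition $\diver A=0$ gives $A_-e_n=e_n$. The functions $r^{n-2}G(rx,re_n)$ are bounded by $C|x-e_n|^{2-n}$. As $r\to0$, a subsequence converges to a solution $u$, away from $e_n$, for the conductivity equal to $I$ in $\{x_n>0\}$ and to $A_-$ in $\{x_n<0\}$. By \eqref{eq:green}, $u=G_0(\cdot-e_n)$ in the upper half-space. The trace of $u$ on $\{x_n=0\}$ has Fourier transform $f(\xi)=e^{-|\xi|}/(2|\xi|)$. Since $u$ is bounded in the lower half-space, its tangential Fourier transform there is $f(\xi)\exp\big(x_n\sqrt{A_-\xi\cdot\xi}\big)$. Continuity of the flux gives $\sqrt{A_-\xi\cdot\xi}=|\xi|$ for $\xi\perp e_n$. Thus $A_-=I$, and $A$ is $C^{0,\alpha}$ near $p$.

Finally, take a point of $W$ very close to $p$, and the largest ball in $W$ centered at that point. Replace $p$ by a point where this ball touches $\p W$.
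\end{proof}

\subsection{Crossing the frontier}

\begin{proposition}\label{prop:cross}
We have $\mathcal R\subset W$.
\end{proposition}

\begin{proof}
Suppose not, and take $p$ and $\mathfrak b$ from Lemma~\ref{lem:frontier}. We may assume that $p=0$ in the chart. Since $\diver A=0$, the weak solutions in the chart are exactly the $C^{2,\alpha}$ solutions of $A:\nabla^2u=0$. To see this, solve the Dirichlet problem for the latter equation in small balls and use uniqueness of weak solutions. We shall prove that $A=I$ near $p$, which contradicts $p\in\p W$.

\emph{Step 1: a conformal magnification.}
Let $\Theta_1$ be a M\"obius map from $B$ onto $\{x_n<0\}$ with $\Theta_1(e_n)=0$ and $\Theta_1(-e_n)=\infty$. Let $\Theta_2$ be a M\"obius map from $\{x_n<0\}$ onto the complement of $\ol{\mathfrak b}$ in $\R^n\cup\{\infty\}$, with $\Theta_2(0)=0$. For small $r>0$, put
\[
\Gamma=\Theta_2\circ(r\Theta_1),\qquad\Phi=\Gamma^{-1},\qquad j=|\Phi'|^{(n-2)/2},
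\]
where $|\Phi'|$ is the conformal factor. On $\mathcal C=\{|x|\le3,\ x_n\ge-1/2\}$, the maps $r^{-1}\Gamma$ converge smoothly to a conformal map as $r\to0$. The pole of $\Phi$ lies in $\mathfrak b$, at distance comparable to $r$ from both $p$ and $\p\mathfrak b$. Hence $j\circ\Gamma$ is comparable to $\sup_{\p\mathfrak b}j$ on $\mathcal C$, uniformly in $r$.

Let $h$ be harmonic on $\R^n$. The function $j\,h\circ\Phi$ is harmonic away from the pole and decays at infinity. Outside any small neighborhood of the pole, it therefore equals $G_0*f$ for some $f\in C_c^\infty(\mathfrak b)$. Replacing $G_0$ by $G$ and using \eqref{eq:green}, we obtain a solution $U_h$ on $\widetilde M$ minus the pole which equals $j\,h\circ\Phi$ on $W$. The maximum principle gives $0<U_1\le\sup_{\p\mathfrak b}j$ outside $\mathfrak b$. It also gives
\begin{equation}\label{eq:comparison}
|U_h|\le U_1\sup_{\p O}|U_h/U_1|\quad\text{in every open set }O\subset\widetilde M\setminus\ol{\mathfrak b}.
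\end{equation}

The functions $v_h=(U_h/j)\circ\Gamma$ equal $h$ outside $B$, and they are bounded on $\mathcal C$ uniformly in $r$. They solve a common equation
\[
\Delta v+H_r:\nabla^2v+b_{1,r}\cdot\nabla v+b_{0,r}v=0.
\]
Its perturbation coefficients vanish outside $B$. They are $O(r^\alpha)$ in $C^{0,\alpha}(\mathcal C)$, because $A(p)=I$. Any limit of $v_h$ as $r\to0$ is harmonic and equals $h$ outside $B$. By the Schauder estimate, $v_h\to h$ in $C^{2,\alpha}$ on compact subsets of the interior of $\mathcal C$.

\emph{Step 2: harmonic coordinates.}
The map $Z=(v_{x_1},\dots,v_{x_n})/v_1$ is the identity outside $B$ and tends to the identity in $C^{2,\alpha}(\{x_n\ge-1/4\})$. For small $r$, it is a diffeomorphism of this half-space onto a set containing $\ol{\R^n_+}$. Define
\[
u_h=(v_h/v_1)\circ Z^{-1}\quad\text{on }\R^n_+.
\]
These functions satisfy (U1) and solve a common second order equation. That equation has no lower order terms, since affine functions are solutions. After normalizing the trace of its principal part, it reads $\Delta u+H:\nabla^2u=0$, where $H$ is trace free, vanishes outside $B$, and tends to zero in $C^{0,\alpha}$ as $r\to0$.

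To verify (U2), apply \eqref{eq:comparison} to the set $O$ obtained by removing from $\widetilde M$ both $\ol{\mathfrak b}$ and the preimage of $\ol B\cap\{x_n\ge s\}$ under $Z\circ\Phi$. Its boundary consists of the preimage of the slice $\ol B\cap\{x_n=s\}$ and of a part of $\p\mathfrak b$. On the latter part, $U_h/U_1=h\circ\Phi$ and $\Phi_n\le s$. This gives (U2). For small $r$, Theorem~\ref{thm:local} shows that $H=0$ near $e_n$.

\emph{Step 3: return to the chart $Y$.}
Put $\Xi=\Gamma\circ Z\circ\Phi$ and $\psi=U_1/(j\circ\Xi)$. By Step 2, the solutions near $p$ are exactly the functions $\psi\cdot f\circ\Xi$ with $f$ harmonic near $0$. On $\mathfrak b$, we have $\psi=1$ and $\Xi$ is the identity. Apply this description to the constant solution $1$. Analyticity forces $f=1$, so $\psi=1$ near $p$. Apply it next to the coordinate functions. In the same way, we find that $\Xi$ is the identity near $p$.

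Thus every harmonic quadratic polynomial solves $A:\nabla^2u=0$ near $p$, and so $A$ is scalar there. Since $\diver A=0$ and $A(p)=I$, we conclude that $A=I$ near $p$. As $n\ge3$, this means that $Y_*g=e$ near $p$.
\end{proof}

\subsection{Proof of the rigidity results}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
By Proposition~\ref{prop:cross}, $W$ is dense. Continuity extends \eqref{eq:green} to all pairs of distinct points of $\widetilde M$. It follows that $Y$ is injective and, by the bounds for $G$ near the diagonal, locally bi-Lipschitz. Since $Y$ is also proper, invariance of domain shows that it is a homeomorphism onto $\R^n$. It is the identity outside $\Omega$, so it maps $M$ onto $\ol\Omega$.

The conductivity $A$ of $Y_*g$ has Green function $G_0(x-y)$. For $u\in C_c^\infty(\R^n)$ we have $u=G_0*(-\Delta u)$, and therefore $\diver(A\nabla u)=\Delta u$. Since $A$ is symmetric, $A=I$ almost everywhere. Thus $g=Y^*e$ almost everywhere.
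\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every point is regular, so Theorem~\ref{thm:rough} applies. The boundary Schauder estimate \cite[Theorem~8.34]{GT} gives $Y\in C^{1,\alpha}(M)$. Hence $g=Y^*e$ everywhere, and $dY$ is invertible. The components of any other boundary fixing isometry are $g$-harmonic and have the same boundary values as those of $Y$. So that isometry equals $Y$.
\end{proof}

\begin{remark}[The unit normal convention]\label{rem:normal}
In \cite{Lin26}, the hypothesis is that $\p_{\nu_g}u_f=\Lambda_ef$ for all smooth $f$. For $g$ as in Theorem~\ref{thm:main}, this implies our hypothesis. Indeed, let $\mu=dS_g/dS_e$ on $\p\Omega$. The total flux of $u_f$ is zero, so $\int\mu\,\Lambda_ef\,dS_e=0$ for all $f$. Hence $\mu$ is constant. The metric $\mu^{-2/(n-2)}g$ then satisfies the hypothesis of Theorem~\ref{thm:main}, so it induces the Euclidean surface measure on $\p\Omega$. This gives $\mu^{-(n-1)/(n-2)}\mu=1$, and thus $\mu=1$. If $g$ is smooth, then $Y$ is smooth by elliptic regularity.
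\end{remark}

\end{document}
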